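\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hyp}[theorem]{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rate}{\mathfrak{r}_n}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Sharp score function estimation on an unknown manifold}
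\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minimax rate of score estimation, at every noise level, when the data have an $s$-smooth density on an unknown $k$-smooth submanifold of dimension $d$ in $\R^D$. For all $d\geq1$, $k\geq 2$ and $0<s\leq k-1$, our upper and lower bounds match up to constants independent of the sample size, of the noise level and of $D$. For fixed $D$, this rate is attained by empirical score matching under derivative constraints, once the Sobolev ball is centered at the projection field of a manifold passing through the data. On connected manifolds, the resulting generative model is minimax optimal in Wasserstein-2 distance, with no logarithmic loss. For the uncentered balls studied by Bonis, Pham Ngoc and Tran, we sharpen the variance bound and remove the logarithmic factor from the Wasserstein-1 rate.
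\end{abstract}

\section{Introduction}

A score-based generative model (SGM) turns an i.i.d.\ sample $X_1,\dots,X_n$ from an unknown probability measure $\mu$ on $\R^D$ into a sampler for an approximation of $\mu$. It relies on the Ornstein--Uhlenbeck process
\[
d\overrightarrow{X}_t=-\overrightarrow{X}_t\,dt+\sqrt2\,dB_t,\qquad \overrightarrow X_0\sim\mu .
\]
Let $\mu_t$ be the law of $\overrightarrow X_t$ and let $\rho_t^\star$ be its score function, the gradient of its log-density. Given a horizon $T$, the time reversal of this process solves
\begin{equation}\label{eq:reverse}
d\overleftarrow{X}_t=\big(\overleftarrow{X}_t+2\rho^\star_{T-t}(\overleftarrow{X}_t)\big)dt+\sqrt2\,dW_t,\qquad \overleftarrow X_0\sim\mu_T,
\end{equation}
see \cite{HP}. The SGM runs \eqref{eq:reverse} from the standard Gaussian measure with estimated scores, and we write $\hat\mu_n^{SGM}$ for the law of its output. We leave time discretization aside and ask two statistical questions when $\mu$ has an $s$-smooth density on an unknown $k$-smooth manifold $\cM$ of dimension $d$. How well can $\rho_t^\star$ be estimated? How close can $\hat\mu_n^{SGM}$ be to $\mu$? \medbreak

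The benchmark for the second question is the minimax Wasserstein rate $n^{-(s+1)/(2s+d)}$, for $d\geq3$ \cite{NWB,Divol,TY23}. Following the analysis of \cite{Oko} on a cube, this rate was reached on manifolds, in $W_1$ and up to logarithmic factors, with specially designed neural networks \cite{TY24,ADR,Zhang,Fu}. The bounds of \cite{Zhang,Fu} are polynomial in $D$. Those of \cite{ADR} are free of $D$ when $\log D=O(\log n)$, and assume $k\geq\frac{d}{d-2}(s+1)$. Bounds in $W_p$ at the slower rate of the empirical measure are given in \cite{CBB}, and $W_2$ bounds for flow matching in \cite{KWL}. Our starting point is the work of Bonis, Pham Ngoc and Tran \cite{BPT}, who replace the networks by a Sobolev ball with radius of order $1/t$. For integers $1\leq s\leq k-3$, they bound the risk of the empirical risk minimizer at each small time, and for $d\geq3$ they deduce that
\[
\E[W_1(\hat\mu_n^{SGM},\mu)]\leq C\log(n)^{3/2}\,n^{-\frac{s+1}{2s+d}}.
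\]
The first question was settled by Dou, Kotekal, Xu and Zhou \cite{DKXZ} for densities on a known flat domain. We are not aware of matching bounds on a manifold. \medbreak

In this work, we first answer that question. Theorem~\ref{thm:minimax} gives the minimax risk as a function of $n$, $t$ and $D$, for all $d\geq1$ and all real $k\geq2$ and $0<s\leq k-1$. It is the rate of the flat case plus one geometric term, which is the only place where $D$ appears. The upper bound uses any manifold of the model that passes through the data. Such a manifold is at distance $n^{-k/d}$ from $\cM$ on average. The logarithm of the Hausdorff rate \cite{AL} disappears for the same reason as in the approximation of functions from random points \cite{KS}. Distance functions anchored at the data were used for score matching in \cite{SHH}. Kernel density estimation on an estimated manifold is due to \cite{Divol}, and its use for score estimation was proposed in \cite{ADR}. \medbreak

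We then turn to empirical risk minimization. Theorem~\ref{thm:erm} improves the variance bound of \cite{BPT} for their classes, and shows that a recentered ball of constant radius attains the minimax rate. Corollary~\ref{cor:sgm} removes the factor $\log(n)^{3/2}$ above, covers $d=1,2$, and replaces $W_1$ by $W_2$ for the recentered classes. As in \cite{SAL}, the last point rests on a stability estimate for the reverse dynamics. Our results are statistical: the estimators use the parameters of the model, and we make no claim about their computational cost. \medbreak

Section~\ref{sec:notation} fixes the notation. Section~\ref{sec:minimax} presents the minimax rate, and Section~\ref{sec:erm} deals with empirical risk minimization and sampling. The technical proofs are gathered in Section~\ref{sec:proofs}.

\section{Notation}\label{sec:notation}

We write $|\cdot|$ for the Euclidean norm and for the operator norm of multilinear maps, $\nu(\phi)=\int\phi\,d\nu$, and $\mu_n$ for the empirical measure. Throughout, $Z$ is a standard Gaussian vector of $\R^D$ independent of everything else. We set $\|U\|_q=\E[|U|^q]^{1/q}$, and write $\|U\|_{q,Z}$ when the expectation is over $Z$ only.

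For $\beta>0$, the H\"older norm $\|g\|_{\cH^\beta}$ is the maximum of the sup norms of the derivatives of order $j<\beta$ and of the $(\beta-\lceil\beta\rceil+1)$-H\"older constant of the derivative of order $\lceil\beta\rceil-1$. Thus $\cH^j=W^{j,\infty}$ for integers, and we set $\cH^0=L^\infty$. The Taylor polynomials of $g\in\cH^\beta$ are those of degree $\lceil\beta\rceil-1$.

We index time by the noise level $\sigma=\sqrt{e^{2t}-1}$ and put $\bar\sigma=\min(\sigma,1)$. Let $\varphi_\sigma$ be the density of $\sigma Z$. For a probability measure $\nu$, let $\nu^\sigma=\nu*\varphi_\sigma$, which we identify with its density. We define the posterior law and its mean by
\[
\kappa_\nu(x,y)=\frac{\varphi_\sigma(x-y)}{\nu^\sigma(x)},\qquad \Pi^\nu_x=\kappa_\nu(x,\cdot)\,\nu,\qquad m_\nu(x)=\int y\,\Pi_x^\nu(dy),
\]
so that the score of $\nu^\sigma$ is $\rho^\nu_\sigma(x)=(m_\nu(x)-x)/\sigma^2$. Let $\rho_\sigma=\rho^\mu_\sigma$. Since $e^t\overrightarrow X_t\sim\mu^\sigma$, every vector field $g$ satisfies
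\begin{equation}\label{eq:scaling}
\|e^tg(e^t\,\cdot)-\rho_t^\star\|^2_{L^2(\mu_t)}=(1+\sigma^2)\,\|g-\rho_\sigma\|^2_{L^2(\mu^\sigma)} .
\end{equation}
Estimating $\rho_t^\star$ and estimating $\rho_\sigma$ are therefore the same problem.

The positive constants $c,C$ depend only on the parameters $d,s,k,L$ introduced below and on the order of the moments considered. In Section~\ref{sec:erm} and in the proofs of its results, they may also depend on $D$, $R$ and $\ell$. We always assume that $n$ is larger than such a constant.

\section{The minimax rate of score estimation}\label{sec:minimax}

\subsection{Setting}

Fix $1\leq d<D$, real numbers $k\geq2$, $0<s\leq k-1$ and $L\geq1$, and let $\tau=1/L$. Let $\mathfrak M$ be the set of compact $d$-dimensional submanifolds $\cM\subset B(0,L)\subset\R^D$ without boundary such that
\begin{itemize}
\item $\cM$ has reach at least $\tau$ and volume at most $L$;
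\item for each $y\in\cM$, there is a map $\psi_y$ from the ball $B(0,\tau/4)$ of $T_y\cM$ to $(T_y\cM)^\perp$, with $\|\psi_y\|_{\cH^k}\leq L$, such that the image of $\Psi_y(z)=y+z+\psi_y(z)$ lies in $\cM$ and contains $\cM\cap B(y,\tau/4)$.
\end{itemize}

\begin{hyp}\label{hyp}
The measure $\mu$ has a density $f$ with respect to the volume measure of some $\cM\in\mathfrak M$, with $1/L\leq f\leq L$ and $\|f\circ\Psi_y\|_{\cH^s}\leq L$ for all $y\in\cM$. We denote by $\cP$ the set of these measures.
\end{hyp}

This assumption is in force throughout. Every measure considered in the diffusion setting of \cite{BPT} satisfies it for $L$ large enough. In the chart $\Psi_y$, the measure $\mu$ has density $\tilde f=(f\circ\Psi_y)\det(I+\nabla\psi_y^T\nabla\psi_y)^{1/2}$, and $\|\tilde f\|_{\cH^s}\leq C$ because $s\leq k-1$.

Let $\pi_y$ be the orthogonal projection on $T_y\cM$, let $\delta_\cM$ be the distance to $\cM$, and let $p_\cM(x)$ be a nearest point to $x$ in $\cM$, chosen measurably. The following facts come from the charts and from \cite[Theorems 4.8 and 4.18]{Federer}. The vector $x-p_\cM(x)$ is normal to $\cM$. The map $p_\cM$ is $2$-Lipschitz on $\{\delta_\cM\leq\tau/2\}$, and $p_\cM(y+\xi)=y$ if $\xi$ is normal at $y$ and $|\xi|<\tau$. For $y,y'\in\cM$, $x\in\R^D$ and $r>0$,
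\begin{gather}
|\pi_y^\perp(y'-y)|\leq\frac{|y'-y|^2}{2\tau},\qquad |\pi_y-\pi_{y'}|\leq C|y-y'|,\label{eq:reach}\\
\mu(B(y,r))\geq c\min(r,1)^d,\qquad \mu(B(x,r))\leq Cr^d.\label{eq:ahlfors}
\end{gather}

The problem has two scales, the spacing of the sample and the usual bandwidth:
\[
\eps=n^{-1/d},\qquad h=n^{-1/(2s+d)}.
\]

\begin{theorem}\label{thm:minimax}
Define
\[
\rate(\sigma)=\begin{cases}
n^{-\frac{2(s-1)}{2s+d}}+\sigma^{2(s-1)}+\min\Big(\dfrac{n^{-2k/d}}{\sigma^4},\dfrac{D}{\sigma^2}\Big)&\text{if }\sigma\leq h,\\[2mm]
n^{-1}\sigma^{-(d+2)}&\text{if }h<\sigma\leq1,\\[1mm]
n^{-1}\sigma^{-4}&\text{if }\sigma>1.
\end{cases}
\]
There exists $L_0(d,s,k)$ such that, if $L\geq L_0$, then for all $D>d$, $\sigma>0$ and $n\geq n_0$,
\[
c\,\rate(\sigma)\leq\inf_{\hat\rho}\sup_{\mu\in\cP}\E\big[\|\hat\rho-\rho_\sigma\|^2_{L^2(\mu^\sigma)}\big]\leq C\,\rate(\sigma).
\]
The infimum is over all estimators, and $c,C,n_0$ depend only on $d,s,k,L$. The upper bound holds for every $L$.
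\end{theorem}

\begin{remark}
Without the minimum, and for $d=1$, this is the rate found in \cite{DKXZ} on an interval. The minimum is the price of not knowing $\cM$. It saturates at $D/\sigma^2$ because, at very small noise, the point where the score is evaluated locates $\cM$ better than the sample does.
\end{remark}

The lower bound is proved in Section~\ref{sec:lower}. We now describe an estimator attaining the upper bound.

\subsection{Score function estimator}\label{sec:plugin}

Independence from $D$ comes from the following bound on posterior densities.

\begin{lemma}\label{lem:posterior}
Let $\nu$ be a compactly supported probability measure satisfying the lower bound in \eqref{eq:ahlfors} on its support, and let $y_0\in\R^D$ be at distance $\delta$ from this support. For all $\sigma>0$, $q\geq1$ and $y$ in the support,
\[
\|\kappa_\nu(y_0+\sigma Z,y)\|_{q,Z}\leq C\bar\sigma^{-d}\exp\Big(\frac{C\delta^2-c|y-y_0|^2}{\sigma^2}\Big).
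\]
\end{lemma}

For $\sigma>h$, the score of the smoothed empirical measure needs no regularization.

\begin{proposition}\label{prop:empirical}
If $\sigma\geq\eps$, then $\E[\|m_{\mu_n}-m_\mu\|^2_{L^2(\mu^\sigma)}]\leq C\bar\sigma^{2-d}/n$.
\end{proposition}

For $\sigma\leq h$, we choose any $\cN\in\mathfrak M$ that contains the sample and has a sample point in each connected component. The union of the components of $\cM$ that meet the sample is such a manifold, so one exists. We fix a measurable choice, and our bounds do not depend on it.

\begin{lemma}\label{lem:interp}
There are random variables $r(y)\in(0,1]$, $y\in\cM$, with $\|r(y)\|_q\leq C\eps$ for every $q$, and an event $\Omega$ with $\PP(\Omega^c)\leq Ce^{-cn}$, such that every $\cN\in\mathfrak M$ containing the sample has the following properties.
\begin{itemize}
\item[(i)] If $\delta_\cM(x)\leq\tau/4$ and $y=p_\cM(x)$, then
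\[
|p_\cN(x)-y|\leq C\big(r(y)^k+r(y)^{k-1}\delta_\cM(x)\big).
\]
\item[(ii)] On $\Omega$, if each component of $\cN$ meets the sample, then $p_\cN$ is a bijection from $\cM$ to $\cN$ that changes distances by a factor at most $2$. Its Jacobian satisfies $|J(y)-1|\leq Cr(y)^{k-1}\leq1/2$.
\end{itemize}
\end{lemma}

If $s\leq1$, let $\hat f=1$. If $s>1$, take a smooth function $K$ with compact support in $(0,1)$ such that $\int_{\R^d}K(|u|^2)|u|^jdu=1_{j=0}$ for all integers $0\leq j\leq s$, and let
\[
\hat f(x)=\frac1{nh^d}\sum_{i=1}^nK\Big(\frac{|x-X_i|^2}{h^2}\Big).
\]
Let $\vartheta:\R\to[1/(2L),2L]$ be smooth, with bounded derivatives, and equal to the identity on $[1/L,L]$. We define $\hat\mu$ as the probability measure on $\cN$ with density proportional to $\vartheta(\hat f)$.

\begin{proposition}\label{prop:plugin}
If $\sigma\leq h$, then
\[
\E\Big[\int W_1(\Pi_x^{\hat\mu},\Pi^\mu_x)^2\,\mu^\sigma(dx)\Big]\leq C\big(\eps^{2k}+\sigma^4h^{2(s-1)}+\sigma^{2(s+1)}\big).
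\]
\end{proposition}

The upper bound of Theorem~\ref{thm:minimax} follows. For $\sigma>h$, use $\rho_\sigma^{\mu_n}$ and Proposition~\ref{prop:empirical}. For $\sigma\leq h$ and $D\sigma^2\geq\eps^{2k}$, use $\rho^{\hat\mu}_\sigma$ and $|m_{\hat\mu}(x)-m_\mu(x)|\leq W_1(\Pi_x^{\hat\mu},\Pi_x^\mu)$. In the remaining case use $0$. Its risk is at most $D/\sigma^2$, because for $X\sim\mu$,
\begin{equation}\label{eq:tweedie}
\rho_\sigma(X+\sigma Z)=-\E[Z\mid X+\sigma Z]/\sigma .
\end{equation}

\section{Score estimation via derivative constraints}\label{sec:erm}

\subsection{Score function estimator}

Given a class $\cF$ of vector fields, let $\hat\rho_\sigma$ minimize over $\cF$ the empirical loss
\[
\widehat L_\sigma(g)=\frac1n\sum_{i=1}^n\big\|g(X_i+\sigma Z)+Z/\sigma\big\|_{2,Z}^2 .
\]
Up to an additive constant and the scaling \eqref{eq:scaling}, this is the loss used in \cite{BPT}, see \cite{Vincent}. Fix an integer $\ell>\max(k,D/2+1)$. For a smoothness $0<\beta\leq k$, a bandwidth $b\leq1$ and a radius $A$, let
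\[
\cV(\beta,b,A)=\big\{v:\R^D\to\R^D\ \big|\ \|v\|_{\cH^\beta}\leq A,\ \ \|\nabla^jv\|_\infty\leq Ab^{\beta-j}\text{ for }\beta<j\leq\ell\big\}.
\]
For $\beta\leq0$, we set $\cV(\beta,b,A)=\{0\}$. These sets are convex and compact for locally uniform convergence, so $\widehat L_\sigma$ has a unique minimizer on each of their translates. Up to scaling and to the values of $R$ and $\ell$, the classes of \cite{BPT} are the sets $\cV(s+1,b,R/\sigma^2)$.

\begin{theorem}\label{thm:erm}
Let $R$ and $C_0$ be sufficiently large constants.
\begin{itemize}
\item[(a)] Let $s\geq1$, $s+1\leq\beta\leq k$ and $\max(\sigma,C_0(\log(n)/n)^{1/d})\leq b\leq1$. If $\cF=\cV(\beta,b,R(\sigma^{-2}+b^{s-1-\beta}))$, then
\[
\E\big[\|\hat\rho_\sigma-\rho_\sigma\|^2_{L^2(\mu^\sigma)}\big]\leq C\Big(b^{2(s-1)}+\frac{b^{2\beta}}{\sigma^4}+\frac1{nb^{d+2}}\Big).
\]
\item[(b)] Let $0<s\leq k-1$, let $\cN$ be as in Section~\ref{sec:plugin}, and let
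\[
\cF=\begin{cases}\text{all measurable vector fields}&\text{if }\sigma>h,\\
\sigma^{-2}(p_\cN-\id)+\cV(s-1,h,R)&\text{if }\eps^k\leq\sigma\leq h,\\
\{0\}&\text{if }\sigma<\eps^k.\end{cases}
\]
Then $\E[\|\hat\rho_\sigma-\rho_\sigma\|^2_{L^2(\mu^\sigma)}]\leq C\,\rate(\sigma)$ for all $\sigma>0$.
\end{itemize}
\end{theorem}

\begin{remark}
For $\beta=s+1$, the radius in (a) is of order $R/\sigma^2$, as in \cite{BPT}. With $b=h$, their variance term exceeds ours by a factor at least of order $(h/\sigma)^2$. On the other hand, the number of derivatives they constrain depends on $d$ rather than on $D$. For $\beta=k$ and $b=h$, the class in (a) does not depend on the data and is already minimax optimal when $h^{k-s+1}\leq\sigma^2\leq h^2$. We do not know whether an uncentered ball can be optimal at all smaller noise levels.
\end{remark}

\subsection{Bias term}

As in \cite{BPT}, we separate the singular part of the score. Write
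\[
\rho_\sigma=-\xi/\sigma^2+v_\sigma,\qquad \xi=\id-p_\cM,\qquad v_\sigma=(m_\mu-p_\cM)/\sigma^2 .
\]
The fields $\xi$ and $v_\sigma$ have better Taylor expansions at the points of $\cM$ than on a neighborhood of $\cM$. This is what allows us to reach $k=s+1$.

\begin{lemma}\label{lem:bias}
Let $\sigma\leq1$ and $\delta=\delta_\cM$. The following bounds hold on $\R^D$.
\begin{itemize}
\item[(i)] $|v_\sigma|\leq C\sigma^{\min(s,1)-1}(1+\delta/\sigma)^2$.
\item[(ii)] If $s>1$, there is $\tilde v$ with $\|\tilde v\|_{\cH^{s-1}}\leq C$ and $|v_\sigma-\tilde v|\leq C\sigma^{s-1}(1+\delta/\sigma)^{s+1}$.
\item[(iii)] There is $\tilde\xi$ with $\|\tilde\xi\|_{\cH^k}\leq C$ and $|\xi-\tilde\xi|\leq C\delta^k$.
\end{itemize}
\end{lemma}

\subsection{Variance term}

The next bound allows the center of the class to depend on the data. Its proof uses second moments in a Hilbert space in place of chaining.

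\begin{proposition}\label{prop:variance}
Let $s\geq1$, $0<\beta\leq k$, $A>0$ and $\max(\sigma,C_0(\log(n)/n)^{1/d})\leq b\leq1$. Let $\cF$ be the translate of $\cV(\beta,b,A)$ by a possibly random vector field with at most linear growth. For any $g_0\in\cF$,
\[
\E\big[\|\hat\rho_\sigma-\rho_\sigma\|^2_{L^2(\mu^\sigma)}\big]\leq C\Big(\E\big[\|g_0-\rho_\sigma\|^2_{L^2(\mu^\sigma+\mu_n^\sigma)}\big]+A^2b^{2\beta}+\frac1{nb^{d+2}}\Big).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:erm}]
Set $\tilde v=0$ if $s\leq1$. Since $\delta_\cM(X+\sigma Z)\leq\sigma|Z|$, Lemma~\ref{lem:bias} gives
\[
\|v_\sigma-\tilde v\|_{L^2(\mu^\sigma)}\leq C\sigma^{s-1},\qquad\|\xi-\tilde\xi\|_{L^2(\mu^\sigma)}\leq C\sigma^k.
\]
Let $K_b$ be a smooth compactly supported kernel on $\R^D$, with bandwidth $b$, whose moments of orders $1$ to $\lceil k\rceil$ vanish. If $\|F\|_{\cH^\alpha}\leq C$ with $0<\alpha\leq\beta$, then $\|K_b*F-F\|_\infty\leq Cb^\alpha$ and $K_b*F\in\cV(\beta,b,Cb^{\alpha-\beta})$. Part (a) follows from Proposition~\ref{prop:variance} with the deterministic field $g_0=K_b*(\tilde v-\tilde\xi/\sigma^2)$, since $\E[\mu_n^\sigma]=\mu^\sigma$.

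In (b), the minimizer for $\sigma>h$ is $\rho_\sigma^{\mu_n}$ and Proposition~\ref{prop:empirical} applies. The case $\sigma<\eps^k$ follows from \eqref{eq:tweedie}. In the remaining range, take $g_0=\sigma^{-2}(p_\cN-\id)+K_h*\tilde v$, so that
\[
g_0-\rho_\sigma=\sigma^{-2}(p_\cN-p_\cM)+K_h*\tilde v-v_\sigma .
\]
Let $x=X+\sigma Z$, where $X$ is either $X_1$ or a new draw from $\mu$. The manifold $\cN$ contains $X_2,\dots,X_n$, which are independent of $x$. Lemma~\ref{lem:interp}(i), applied to these points, gives
\[
\|p_\cN(x)-p_\cM(x)\|_2\leq C\big(\eps^k+\sigma\eps^{k-1}+e^{-c/h^2}\big).
\]
The last term, which accounts for $\delta_\cM(x)>\tau/4$, is at most $C\eps^k$. Moreover,
\begin{equation}\label{eq:cross}
\sigma\eps^{k-1}\leq\eps^k+\sigma^2\eps^{k-2}\leq\eps^k+\sigma^2h^{s-1},
\end{equation}
because $\eps\leq h\leq 1$ and $k-2\geq\max(s-1,0)$. Hence $\E[\|g_0-\rho_\sigma\|^2_{L^2(\mu^\sigma+\mu_n^\sigma)}]\leq C\rate(\sigma)$. If $s\leq1$, then $\hat\rho_\sigma=g_0$. If $s>1$, we conclude by Proposition~\ref{prop:variance}, since $1/(nh^{d+2})=h^{2(s-1)}$.
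\end{proof}

\subsection{Consequences for generative algorithms}

Let $T\geq2\log(nD)$. We run \eqref{eq:reverse} on $[0,T]$ from the standard Gaussian measure, with estimators of $\rho_\sigma$ rescaled as in \eqref{eq:scaling}. For $\sigma>h$, we always use the unconstrained minimizer $\rho_\sigma^{\mu_n}$. Set
\[
\omega_n=\begin{cases}n^{-1/2}&\text{if }d=1,\\ \sqrt{\log(n)/n}&\text{if }d=2,\\ n^{-\frac{s+1}{2s+d}}&\text{if }d\geq3.\end{cases}
\]

\begin{corollary}\label{cor:sgm}
Consider the following choices for $\sigma\leq h$.
\begin{itemize}
\item[(a)] Let $s\geq1$. Use the estimator of Theorem~\ref{thm:erm}(a) with $\beta=s+1$ and $b=\max(h(\sigma/h)^{2/(d+2)},n^{-1/(s+d)})$, and project its values on the ball of radius $2\sqrt{\log n}/\sigma$ as in \cite{BPT}. Then $\E[W_1(\hat\mu_n^{SGM},\mu)]\leq C\omega_n$.
\item[(b)] Use the estimator of Theorem~\ref{thm:erm}(b). Then $\E[W_1(\hat\mu_n^{SGM},\mu)]\leq C\omega_n$. If $\cM$ is connected, then also $\E[W_2(\hat\mu_n^{SGM},\mu)^2]\leq C\omega_n^2$.
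\item[(c)] Use $\rho^{\hat\mu}_\sigma$. Then $\E[W_1(\hat\mu_n^{SGM},\mu)]\leq C\omega_n$, with constants independent of $D$.
\end{itemize}
\end{corollary}

\begin{remark}
For $d\neq2$, the rate $\omega_n$ is minimax optimal in $W_1$, hence in $W_2$ \cite{NWB,Divol,TY23}. For $d=2$, we do not claim that the logarithm is needed in $W_1$, but it is needed in $W_2$. Indeed, let $(e_j)$ be the nonconstant orthonormal spherical harmonics on the $2$-sphere, whose eigenvalues are of order $j$. For small $c,\alpha>0$, the densities proportional to $1+cn^{-1/2}\sum_{j\leq n^\alpha}\theta_je_j$, $\theta_j\in\{0,1\}$, define measures $\mu_\theta\in\cP$, and neighboring hypotheses have $\chi^2$ divergence at most $Cc^2/n$. For bounded densities on the sphere, $W_2$ dominates the $\dot H^{-1}$ norm up to a constant \cite{Peyre}. Thus $W_2(\mu_\theta,\mu_{\theta'})^2\geq c'n^{-1}\sum_j1_{\theta_j\neq\theta_j'}/j$, and Assouad's method gives a lower bound of order $\log(n)/n$.
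\end{remark}

\section{Proofs}\label{sec:proofs}

We will use the following consequence of Markov's inequality for polynomials. There is $\theta_0\in(0,1)$, depending only on $d$ and $k$, such that if $S\subset B(0,r)\subset\R^d$ is $\theta_0r$-dense in this ball, then every polynomial $Q$ of degree less than $k$ satisfies
\begin{equation}\label{eq:norming}
|Q(0)|+r|\nabla Q(0)|\leq C\sup_S|Q| .
\end{equation}
Testing against unit vectors extends this to vector-valued $Q$ with the same constant.

\subsection{Proof of Lemma~\ref{lem:posterior}}

Let $\cE(a)=\exp(\langle Z,a\rangle-|a|^2/2)$ and $a=(y-y_0)/\sigma$. Then $\kappa_\nu(y_0+\sigma Z,y)=\cE(a)/I$, where $I=\int\cE((y'-y_0)/\sigma)\,\nu(dy')$. Let $y_1$ be in the support and $a_1=(y_1-y_0)/\sigma$. Jensen's inequality on $B(y_1,\sigma)$ gives
\[
I\geq c\bar\sigma^d\,\cE(a_1)\exp\big(\langle Z,e_1\rangle-|a_1|\big)
\]
for a deterministic vector with $|e_1|\leq1$. We take the geometric mean of this bound for $y_1=y$, with weight $1-\frac1{4q}$, and for $y_1$ nearest to $y_0$, with weight $\frac1{4q}$. With $|a_1|=\delta/\sigma$ and some $|e|\leq1$, we obtain
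\[
\frac{\cE(a)}I\leq C\bar\sigma^{-d}\Big(\frac{\cE(a)}{\cE(a_1)}\Big)^{\frac1{4q}}\exp\big(\langle Z,e\rangle+|a|+|a_1|\big).
\]
The result follows from the Cauchy--Schwarz inequality and from
\begin{equation}\label{eq:half}
\E\Big[\sqrt{\cE(a)/\cE(a_1)}\Big]=e^{\frac{|a-a_1|^2}8-\frac{|a|^2}4+\frac{|a_1|^2}4}\leq e^{-\frac{|a|^2}{16}+\frac{5|a_1|^2}8}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:empirical}}

Fix $y_0\in\cM$. Let $x=y_0+\sigma Z$, $\kappa=\kappa_\mu(x,\cdot)$, $m=m_\mu(x)$ and $N=n\bar\sigma^d\geq1$. By Lemma~\ref{lem:posterior} and \eqref{eq:ahlfors}, for $q\geq1$ and $j\geq0$,
\begin{equation}\label{eq:moments}
\E\int\kappa(y)^q|y-y_0|^j\,\mu(dy)\leq C\bar\sigma^{\,j-d(q-1)}.
\end{equation}
Jensen's inequality for the probability measure $\kappa\mu$ then gives $\|m-y_0\|_4\leq C\bar\sigma$ and $\E[\mu(\kappa^2)^q]\leq\E[\mu(\kappa^{q+1})]\leq C\bar\sigma^{-dq}$.

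We have $m_{\mu_n}(x)-m=U/S$, where $S=\mu_n(\kappa)$ and $U=\int(y-m)\kappa\,d\mu_n$. Given $Z$, these are empirical means with expectations $1$ and $0$. The bounds above and Rosenthal's inequality yield
\[
\E[|U|^2]\leq C\bar\sigma^2/N,\qquad \PP(S<1/2)\leq C\,\E[|S-1|^6]\leq CN^{-3}.
\]

On $\{S<1/2\}$ a crude bound is enough. Let $X_*$ be the sample point nearest to $y_0$ and $\delta=|X_*-y_0|$, so that $\E[\delta^4]\leq C\eps^4$ by \eqref{eq:ahlfors}. The weight of $X_i$ in $\Pi_x^{\mu_n}$ is at most $1$ and at most $\varphi_\sigma(x-X_i)/\varphi_\sigma(x-X_*)$, hence at most the square root of this ratio. By \eqref{eq:half}, its mean over $Z$ is at most $e^{-c|X_i-y_0|^2/\sigma^2}$ when $|X_i-y_0|>5\delta$. Therefore
\[
\E[|m_{\mu_n}(x)-y_0|^4]\leq C\eps^4+n\int|y-y_0|^4e^{-c|y-y_0|^2/\sigma^2}\mu(dy)\leq CN\bar\sigma^4 .
\]
We conclude that
\[
\E[|m_{\mu_n}(x)-m|^2]\leq4\E[|U|^2]+C(N\bar\sigma^4)^{1/2}N^{-3/2}\leq C\bar\sigma^2/N,
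\]
and it remains to integrate over $y_0$.

\subsection{Proof of Lemma~\ref{lem:interp}}

Let $c_0$ be a small constant. Define $r(y)$ as the smallest $r\in\{2^{-j}c_0:j\geq0\}$ such that the points $z\in B(0,r)$ for which $\Psi_y(z)$ is a sample point are $\theta_0r$-dense in $B(0,r)$. Set $r(y)=1$ if there is no such $r$. The condition holds at scale $r$ as soon as a bounded number of sets of mass at least $cr^d$ all meet the sample. Hence $\PP(r(y)>u)\leq Ce^{-cnu^d}$, which gives the moment bounds. For a small constant $c_1$, let $\Omega$ be the event that the sample is $c_1$-dense in $\cM$. Then $\PP(\Omega^c)\leq Ce^{-cn}$, and $\sup_yr(y)\leq Cc_1$ on $\Omega$. \medbreak

\noindent\textbf{Step 1:} proof of (i). The claim is trivial if $r(y)=1$, so assume that $r=r(y)\leq c_0$. Let $X$ be a sample point with $|X-y|\leq2r$. Let $\pi$ and $\psi$ be the tangent projection and the graph function of $\cN$ at $X$, and define on $B(X,\tau/4)$
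\[
F(x)=\pi^\perp(x-X)-\psi(\pi(x-X)).
\]
This map vanishes on $\cN$, and $x-F(x)\in\cN$. The map $F\circ\Psi_y$ has bounded $\cH^k$ norm and vanishes on a $\theta_0r$-dense subset of $B(0,r)$, so its Taylor polynomial at $0$ is $O(r^k)$ on this subset. By \eqref{eq:norming}, $|F(y)|\leq Cr^k$ and $|\nabla F(y)e|\leq Cr^{k-1}$ for unit vectors $e\in T_y\cM$. Let $\hat y=p_\cN(y)$ and let $\hat\pi_y$ be the projection on $T_{\hat y}\cN$. Since $e-\nabla F(\hat y)e\in T_{\hat y}\cN$ and both tangent spaces have dimension $d$,
\begin{equation}\label{eq:close}
|\hat y-y|\leq Cr^k,\qquad|\hat\pi_y-\pi_y|\leq Cr^{k-1}.
\end{equation}
The point $x'=\hat y+\hat\pi_y^\perp(x-y)$ satisfies $p_\cN(x')=\hat y$ and $|x-x'|\leq C(r^k+r^{k-1}|x-y|)$. Both $x$ and $x'$ are within $\tau/2$ of $\cN$, where $p_\cN$ is $2$-Lipschitz. This proves (i). \medbreak

\noindent\textbf{Step 2:} proof of (ii). For $y,y'\in\cM$, let $\Delta=(y'-y)-(\hat y'-\hat y)$. On $\Omega$ we have $|\hat y'-\hat y|\leq2|y'-y|$. Moreover, $\hat\pi_y\Delta=(\hat\pi_y-\hat\pi_{y'})(y'-\hat y')$ and $|y'-\hat y'|\leq|y-\hat y|+|y'-y|$. We bound this term and $\hat\pi_y^\perp\Delta$ by applying \eqref{eq:reach} to both manifolds, together with \eqref{eq:close}. This gives
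\[
|\Delta|\leq C\big(r(y)^{k-1}+|y'-y|\big)|y'-y| .
\]
The bound on $J$ follows at every point of differentiability, and we set $J=1$ on the remaining null set. We also get $|\hat y'-\hat y|\geq|y'-y|/2$ when $|y'-y|\leq c$. For the other pairs, this inequality follows from \eqref{eq:close} if $c_1$ is small. Thus $p_\cN$ is continuous and injective on $\cM$. Its image is compact, and open in $\cN$ by invariance of domain. As it contains the sample, it is all of $\cN$.

\subsection{Proof of Proposition~\ref{prop:plugin}}

The event $\Omega^c$ contributes at most $Ce^{-cn}\leq C\eps^{2k}$. On $\Omega$, write $\hat y=p_\cN(y)$ and $V(y)=\hat y-y$, and recall that $\|V(y)\|_q\leq C\eps^k$. By the area formula, $\hat\mu$ is the image of $g\mu/\mu(g)$ under $y\mapsto\hat y$, where
\[
g(y)=J(y)\,\vartheta(\hat f(\hat y))/f(y)\in[c,C].
\]
Let $\varpi(u)=u^s$ if $s\leq1$ and $\varpi(u)=h^{s-1}u$ if $s>1$. \medbreak

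\noindent\textbf{Step 1:} we show that
\begin{equation}\label{eq:increments}
\|1_\Omega\,(g(y)-g(y'))\|_2\leq C\big(\eps^{k-1}+\varpi(|y-y'|)\big).
\end{equation}
The factor $J$ contributes $C\eps^{k-1}$, which settles the case $s\leq1$. Let $s>1$. Distinguishing whether or not $|V(y)|\leq h$, we have
\[
|\vartheta(\hat f(\hat y))-\vartheta(\hat f(y))|\leq Ch^{-1}|V(y)|\big(1+h^{-d}\mu_n(B(y,2h))\big),
\]
and the right-hand side has $L^2$ norm at most $C\eps^k/h\leq C\eps^{k-1}$. Let $\zeta=\hat f-f$ on $\cM$. The function $G(z,a)=\vartheta(a+z)/a$, for $a\in[1/L,L]$, satisfies $G(0,a)=1$, $|\partial_zG|\leq C$ and $|\partial_aG|\leq C|z|$. The increment of $\vartheta(\hat f)/f=G(\zeta,f)$ is thus at most $C|\zeta(y)-\zeta(y')|+C|\zeta(y)||y-y'|$. By integration along a path in a chart when $y$ and $y'$ are close, it is enough to show that, for unit vectors $e\in T_y\cM$,
\[
\|\zeta(y)\|_2\leq Ch^s,\qquad\|\partial_e\zeta(y)\|_2\leq Ch^{s-1}.
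\]
The variances have the right order by \eqref{eq:ahlfors}, since $1/(nh^d)=h^{2s}$. For the means, let $N_h(u)=|u|^2+|\psi_y(hu)|^2/h^2$. Then
\begin{align*}
\E[\hat f(y)]&=\int K(N_h(u))\tilde f(hu)\,du,\\
\E[\partial_e\hat f(y)]&=-\frac2h\int\langle u,e\rangle K'(N_h(u))\tilde f(hu)\,du .
\end{align*}
For $a\in\{0,1\}$ and $|u|\leq1$, Taylor expansions give
\[
K^{(a)}(N_h(u))\tilde f(hu)=\sum_{0\leq j<s}h^j\sum_{0\leq i\leq j/2}K^{(a+i)}(|u|^2)H_{i,j}(u)+O(h^s),
\]
where $H_{i,j}$ is a homogeneous polynomial of degree $j+2i$. In polar coordinates, after $a+i$ integrations by parts, the integral of the term $(i,j)$ against $\langle u,e\rangle^a$ is a multiple of $\int K(|u|^2)|u|^{j-a}du$. It therefore vanishes for $j>a$. The term $j=0$ vanishes by parity when $a=1$. The terms $j=a$ give $\tilde f(0)=f(y)$ and $\partial_e\tilde f(0)=\partial_ef(y)$ respectively. This proves \eqref{eq:increments}. \medbreak

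\noindent\textbf{Step 2:} comparison of the posteriors. Fix a sample in $\Omega$ and $y_0\in\cM$. Let $x=y_0+\sigma Z$, $\delta=|V(y_0)|$ and $W=W_1(\Pi^{\hat\mu}_x,\Pi^\mu_x)$. The measure $\hat\mu$ satisfies \eqref{eq:ahlfors} on $\cN$. If $\delta>\sigma$, we apply Lemma~\ref{lem:posterior} outside $B(y_0,C\delta)$. It shows that both posteriors have expected second moment at most $C\delta^2$ around $y_0$, so that $\|W\|_{2,Z}\leq C|V(y_0)|$.

Suppose now that $\delta\leq\sigma$. Consider the probability densities with respect to $\mu$
\[
a(y)=\kappa_\mu(x,y),\qquad\hat a(y)=\kappa_{\hat\mu}(x,\hat y)g(y)/\mu(g).
\]
Since $|\hat y-y_0|\geq|y-y_0|/2-\sigma$, Lemma~\ref{lem:posterior} bounds $\|a(y)\|_{6,Z}$ and $\|\hat a(y)\|_{6,Z}$ by $\Gamma(y)=C\sigma^{-d}e^{-c|y-y_0|^2/\sigma^2}$. We have
\[
W\leq\int|V|\,\hat a\,d\mu+\iint|y-y_0|\,\big|\hat a(y)a(y')-a(y)\hat a(y')\big|\,\mu(dy)\mu(dy').
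\]
We now use $|\alpha-\alpha'|\leq(\alpha+\alpha')|\log(\alpha/\alpha')|$. The normalizing constants cancel in the logarithm:
\[
\log\frac{\hat a(y)a(y')}{a(y)\hat a(y')}=\log\frac{g(y)}{g(y')}+U(y)-U(y'),\quad U(y)=\frac{\langle x-y-V(y)/2,V(y)\rangle}{\sigma^2}.
\]
As $|V(y)|\leq\sigma+|y-y_0|$, we have $\|U(y)\|_{6,Z}\leq C\sigma^{-2}(\sigma+|y-y_0|)|V(y)|$. The inequalities of H\"older and Minkowski give, after a change of the constants in $\Gamma$,
\[
\|W\|_{2,Z}\leq\iint\Gamma(y)\Gamma(y')\big(|V(y)|+|V(y')|+\sigma|g(y)-g(y')|\big)\mu(dy)\mu(dy').
\]
Finally, we take the $L^2$ norm over the sample in both cases. By Minkowski's inequality, \eqref{eq:increments} and \eqref{eq:ahlfors},
\[
\|1_\Omega W\|_2\leq C\big(\eps^k+\sigma\eps^{k-1}+\sigma\varpi(\sigma)\big).
\]
We conclude with the elementary inequality \eqref{eq:cross} and an integration over $y_0$.

\subsection{Proof of the lower bound in Theorem~\ref{thm:minimax}}\label{sec:lower}

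Let $\chi:\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. In each step, $\Lambda$ is a large constant and $c_1$ a small one.

In Steps 1 and 2, the measures are supported on the unit sphere of $\R^{d+1}$, whose uniform law we denote by $\mu_0$. Then $\mu^\sigma$ is a product measure on $\R^{d+1}\times\R^{D-d-1}$. Keeping the first $d+1$ components of an estimator and averaging over the other variables does not increase its risk. We may thus assume that $D=d+1$ in these two steps. \medbreak

\noindent\textbf{Step 1:} perturbations of the density. Let $b_0$ be a small constant, let $\Lambda\sigma\leq b\leq b_0$, and set $a=c_1\min(b^s,(nb^d)^{-1/2})$. Choose at least $cb^{-d}$ points $z_j$ on the sphere that are $4b$-separated, and unit vectors $e_j\perp z_j$. For $\theta_j\in\{0,1\}$, let
\[
\phi_j(y)=\frac ab\langle y,e_j\rangle\,\chi\Big(\frac{|y-z_j|}b\Big),\qquad\mu_\theta=\Big(1+\sum_j\theta_j\phi_j\Big)\mu_0 .
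\]
By symmetry $\mu_0(\phi_j)=0$, and $\mu_\theta\in\cP$ since $a\leq c_1b^s$. If $\theta$ and $\theta'$ differ in one coordinate, the $\chi^2$ divergence of the two measures is at most $Ca^2b^d\leq Cc_1^2/n$. The laws of the two samples are then at total variation distance at most $1/2$.

We have $\mu_\theta^\sigma=G_\theta\,\mu_0^\sigma$, where $G_\theta=1+\sum_j\theta_j\Phi_j\in[1/2,3/2]$ and $\Phi_j(x)=\Pi_x^{\mu_0}(\phi_j)$. If $Y\sim\Pi_x^{\mu_0}$, then $\nabla\Phi_j(x)=\sigma^{-2}\Cov(Y,\phi_j(Y))$. Write $\bar x=x/|x|$ and consider the disjoint sets
\[
U_j=\{x:\ 1/2\leq|x|\leq2,\ |\bar x-z_j|\leq b/4\},
\]
which satisfy $\mu_0^\sigma(U_j)\geq cb^d$. The density of $Y$ is proportional to $e^{-|x||y-\bar x|^2/(2\sigma^2)}$. Hence, for $x\in U_j$, we have $\|Y-\bar x\|_4\leq C\sigma$ and $\Var\langle Y,e_j\rangle\geq c\sigma^2$. Moreover, $|\phi_j(y)-\frac ab\langle y,e_j\rangle|\leq Ca|y-\bar x|^2/b^2$, and $\sum_i\theta_i\phi_i$ is $Ca/b$-Lipschitz. It follows that, on $U_j$,
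\[
\partial_{e_j}\Phi_j\geq(c-C/\Lambda)\,a/b,\qquad|\nabla G_\theta|\leq Ca/b,\qquad|\Phi_j|\leq a.
\]
If $\theta'$ is obtained from $\theta$ by changing $\theta_j$ from $0$ to $1$, then on $U_j$,
\[
|\rho_\sigma^{\mu_{\theta'}}-\rho_\sigma^{\mu_\theta}|=\Big|\frac{\nabla\Phi_j}{G_{\theta'}}-\frac{\Phi_j\nabla G_\theta}{G_\theta G_{\theta'}}\Big|\geq\frac{ca}b .
\]
The loss at $\theta$ is at least $\frac12\sum_j\int_{U_j}|\hat\rho-\rho_\sigma^{\mu_\theta}|^2d\mu_0^\sigma$. Assouad's method \cite[Chapter 2]{Tsybakov} thus bounds the minimax risk from below by $ca^2/b^2$. The choice $b=\Lambda\sigma$ gives $c/(n\sigma^{d+2})$ for $h<\sigma\leq b_0/\Lambda$, and $c\sigma^{2(s-1)}$ for $\sigma\leq h$. The choice $b=\Lambda h$ gives $ch^{2(s-1)}$ for $\sigma\leq h$. \medbreak

\noindent\textbf{Step 2:} large noise. Let $\sigma\geq b_0/\Lambda$, $a=c_1n^{-1/2}$ and $\mu_1=(1+ay_1)\mu_0$. The first component of $m_{\mu_1}(x)-m_{\mu_0}(x)$ is at least $\frac a2\Var(Y_1)$, where $Y\sim\Pi_x^{\mu_0}$. The mean of this variance under $\mu_0^\sigma$ is the least mean squared error for estimating the first coordinate of $X\sim\mu_0$ from $X+\sigma Z$. It is positive and nondecreasing in $\sigma$, hence at least $c$. Le Cam's two-point method gives the bound $c/(n\sigma^4)$. \medbreak

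\noindent\textbf{Step 3:} perturbations of the manifold. If $\eps/\Lambda\leq\sigma\leq h$, the minimum in $\rate(\sigma)$ is at most $C\eps^{2(k-2)}\leq Ch^{2(s-1)}$ and Step 1 suffices. Assume that $\sigma\leq\eps/\Lambda$. Let $q=D-d$, write $x=(x',x'')\in\R^d\times\R^q$, and set $a=c_1\min(\eps^k,\sqrt q\,\sigma)$.

Fix a smooth closed connected hypersurface $\cM_0\subset\R^{d+1}$ whose intersection with $[-2,2]^{d+1}$ is $[-2,2]^d\times\{0\}$. Choose at least $cn$ points $z_j\in[-1/2,1/2]^d$ that are $4\eps$-separated. For $\theta_j\in\{\pm a/\sqrt q\}^q$, let
\[
\psi_\theta(z)=\sum_j\theta_j\,\chi(|z-z_j|/\eps).
\]
Let $\mu_\theta$ be the image of the uniform law on $\cM_0$ when its flat part is moved by $(z,0)\mapsto(z,\psi_\theta(z))$. We have $\|\psi_\theta\|_{\cH^k}\leq Cc_1$, whatever $q$ is. After multiplication by a cutoff in $x_{d+1}$, this displacement extends to a diffeomorphism of $\R^D$ at $\cH^k$ distance $Cc_1$ from the identity. The reach of the support is therefore bounded from below \cite[Theorem 4.19]{Federer}, and its charts are bounded in $\cH^k$. On the graph, the density is proportional to $\det(I+\nabla\psi_\theta^T\nabla\psi_\theta)^{-1/2}$, which is bounded in $\cH^{k-1}$. Thus $\mu_\theta\in\cP$ for $L\geq L_0(d,s,k)$.

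Draw $\theta$ uniformly, then draw $X,X_1,\dots,X_n$ independently from $\mu_\theta$, and let $x=X+\sigma Z$. Let $F$ be the event that the first $d+1$ coordinates of $x$ lie in $[-1,1]$. Given $\theta$, the posterior mean is the best predictor of $X$ from $x$, so
\[
\E\big[|m''_{\mu_\theta}(x)-X''|^21_F\big]\leq\E\big[|\psi_\theta(x')-X''|^21_F\big]\leq C\frac{a^2\sigma^2}{\eps^2}+Ce^{-c/\sigma^2}\leq\frac{Ca^2}{\Lambda^2}.
\]
The exponential term accounts for the case where $X$ is not on the graph, and the last inequality uses $a\geq c_1\sigma^k$.

Now let $\hat\rho$ be an estimator and $\hat m=\id+\sigma^2\hat\rho$. With probability at least $c$, the point $X$ lies on the graph above some ball $B(z_j,\eps/2)$ and no sample point lies on the graph above $B(z_j,\eps)$. Given this event, $X'$ and the sample, the vector $X''=\theta_j$ is uniform and is observed only through $\theta_j+\sigma Z''$. As $a/\sqrt q\leq\sigma$, any guess of the sign of one of its coordinates is wrong with probability at least $\PP(Z_1>1)$. The event $F^c$ has conditional probability at most $Ce^{-c/\sigma^2}$. Summing over the $q$ coordinates gives
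\[
\E\big[|\hat m''(x)-X''|^21_F\big]\geq ca^2,
\]
with $c$ independent of $\Lambda$. For $\Lambda$ large, the triangle inequality yields $\E[|\hat m(x)-m_{\mu_\theta}(x)|^2]\geq ca^2$. We conclude by dividing by $\sigma^4$, since $q\geq D/(d+1)$.

\subsection{Proof of Lemma~\ref{lem:bias}}

Let $c_0$ be a small constant. Since $|v_\sigma|\leq2L/\sigma^2$ and $|\xi|=\delta$, it is enough to prove the bounds on $\{\delta<c_0\}$.

We use Whitney's extension theorem \cite[Chapter VI, Theorem 4]{Stein} as follows. Suppose that for each $y\in\cM$ there is a polynomial $Q_y$ of degree less than $\beta$, with bounded coefficients, such that
\begin{equation}\label{eq:whitney}
|g(x)-Q_y(x)|\leq C|x-y|^\beta\quad\text{on }B(y,c_0).
\end{equation}
For nearby $y,y'$, the equivalence of norms on polynomials, applied on $B(y,|y-y'|)$, gives $|\nabla^j(Q_y-Q_{y'})(y)|\leq C|y-y'|^{\beta-j}$ for $j<\beta$. By Whitney's theorem, the $Q_y$ are the Taylor polynomials of some $\tilde g$ with $\|\tilde g\|_{\cH^\beta}\leq C$ on $\R^D$. In particular, $|g-\tilde g|\leq C\delta^\beta$ on $\{\delta<c_0\}$. \medbreak

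\noindent\textbf{Step 1:} proof of (iii). Fix $y\in\cM$, and write $\Psi=\Psi_y$ and $\psi=\psi_y$. For $x\in B(y,c_0)$, we have $p_\cM(x)=\Psi(w)$, where $|w|\leq2|x-y|$ and
\[
w=\pi_y(x-y)+\nabla\psi(w)^T\big(\pi_y^\perp(x-y)-\psi(w)\big).
\]
The right-hand side is a contraction in $w$. By the implicit function theorem, $w$ and $\xi$ are bounded in $\cH^{k-1}(B(y,c_0))$. Replacing $\psi$ by its Taylor polynomial at $0$ changes the right-hand side, hence also $w$ and $\Psi(w)$, by $O(|x-y|^k)$. The modified solution is smooth, with bounded derivatives. Thus $\xi$ satisfies \eqref{eq:whitney} with $\beta=k$. \medbreak

\noindent\textbf{Step 2:} proof of (i), and of (ii) for $s<2$. By \eqref{eq:reach}, for $\delta(x)<c_0$ and $y'\in\cM$,
\begin{equation}\label{eq:phase}
\tfrac12|y'-p_\cM(x)|^2\leq|x-y'|^2-\delta(x)^2\leq\tfrac32|y'-p_\cM(x)|^2 .
\end{equation}
We use the chart at $y=p_\cM(x)$. Up to an error $O(e^{-c/\sigma^2})$, the vector $v_\sigma(x)$ is the mean of $u/\sigma+\psi(\sigma u)/\sigma^2$ under the density on $\{|\sigma u|<\tau/4\}$ proportional to
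\[
W(u)=\exp\Big(-\frac{|u|^2}2-\frac{|\psi(\sigma u)|^2}{2\sigma^2}+\frac{\langle\xi,\psi(\sigma u)\rangle}{\sigma^2}\Big)\tilde f(\sigma u).
\]
Since $|\psi(z)|\leq C|z|^2$, we have
\[
W(u)=f(y)e^{-|u|^2/2}+O\big((\sigma^{\min(s,1)}+\delta)e^{-|u|^2/8}\big).
\]
The main term is even, which proves (i).

If $1<s<2$, then $\psi(z)=Q(z)+O(|z|^{s+1})$ with $Q$ quadratic. The function $W_0(u)=e^{-|u|^2/2+\langle\xi,Q(u)\rangle}$ is even, equals $e^{-|u|^2/2}+O(\delta e^{-|u|^2/8})$, and
\[
W(u)=W_0(u)\big(f(y)+\sigma\langle\nabla f(y),u\rangle\big)+O\big((\sigma^s+\delta\sigma^{s-1})e^{-|u|^2/8}\big).
\]
Therefore
\[
v_\sigma(x)=\nabla\log f(y)+\tfrac12\Delta\psi_y(0)+O\big(\sigma^{s-1}(1+\delta/\sigma)\big).
\]
Here $\Delta\psi_y(0)$ is the trace of the second fundamental form at $y$. Since $k\geq s+1$, the main term is a bounded $(s-1)$-H\"older function of $y\in\cM$. We take for $\tilde v$ an extension of it to $\R^D$ with bounded $\cH^{s-1}$ norm. \medbreak

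\noindent\textbf{Step 3:} proof of (ii) for $s\geq2$. We return to the fixed chart of Step 1. We have $v_\sigma=\nabla\log F$, where
\[
F(x)=\sigma^{-d}\int e^{-\frac{|x-y'|^2-\delta(x)^2}{2\sigma^2}}\mu(dy')\geq c
\]
by \eqref{eq:phase}. We split this integral with a smooth cutoff $\chi$, supported in the chart and equal to $1$ on $B(0,\tau/8)$. By \eqref{eq:phase} and Step 1, the outer part has $\cH^s$ norm at most $C\sigma^{-C}e^{-c/\sigma^2}$ on $B(y,c_0)$. In the inner part, we set $z=w+\sigma u$ and use $\nabla\Psi(w)^T\xi=0$. This part becomes
\[
\int e^{-|a_1|^2/2+\langle\xi,a_2\rangle}(\chi\tilde f)(w+\sigma u)\,du,
\]
where
\[
a_1=\int_0^1\nabla\Psi(w+\theta\sigma u)u\,d\theta,\qquad a_2=\int_0^1(1-\theta)\nabla^2\Psi(w+\theta\sigma u)[u,u]\,d\theta .
\]
We have $|a_1|\geq|u|$ and $|\langle\xi,a_2\rangle|\leq|u|^2/4$. As functions of $w$, and uniformly in $\sigma$, these maps satisfy $\|a_1\|_{\cH^s}\leq C|u|$ and $\|a_2\|_{\cH^{s-1}}\leq C|u|^2$. Writing $e^{\langle\xi,a_2\rangle}=1+\langle\xi,a_2\rangle\int_0^1e^{\theta\langle\xi,a_2\rangle}d\theta$, we obtain
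\[
F=F_0+\langle\xi,F_1\rangle,\qquad\|F_0\|_{\cH^s}+\|F_1\|_{\cH^{s-1}}\leq C .
\]
Hence $v_\sigma=v_1+v_2\,\xi$, where $v_1=(\nabla F_0+\nabla\xi^TF_1)/F$ is bounded in $\cH^{s-1}$ and $v_2=\nabla F_1^T/F$ is bounded in $\cH^{s-2}$. Since $|\xi(x)|\leq|x-y|$, replacing $v_2$ by its Taylor polynomial at $y$ (by $0$ if $s=2$) costs $O(|x-y|^{s-1})$. The resulting function is bounded in $\cH^{s-1}$. Thus the continuous function $v_\sigma$ satisfies \eqref{eq:whitney} with $\beta=s-1$, which proves (ii).

\subsection{Proof of Proposition~\ref{prop:variance}}

Write $\|\cdot\|$ and $\|\cdot\|_{(n)}$ for the norms of $L^2(\mu^\sigma)$ and $L^2(\mu_n^\sigma)$. Let $\eta=Ab^\beta$ and $\hat w=\hat\rho_\sigma-g_0$, which belongs to $\mathcal W=\cV(\beta,b,2A)$. Since $\|\hat w\|\leq2A$, we may assume that $b$ is small. For $y\in\cM$, define
\[
\cD w(y)=\E\big[\langle w(y+\sigma Z),\rho_\sigma(y+\sigma Z)+Z/\sigma\rangle\big],
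\]
the expectation being over $Z$. By \eqref{eq:tweedie}, $\mu(\cD w)=0$. Moreover,
\[
\widehat L_\sigma(g)-\widehat L_\sigma(\rho_\sigma)=\|g-\rho_\sigma\|_{(n)}^2+2\mu_n(\cD(g-\rho_\sigma)).
\]
The inequality $\widehat L_\sigma(\hat\rho_\sigma)\leq\widehat L_\sigma(g_0)$ therefore implies
\begin{equation}\label{eq:basic}
\|\hat w\|_{(n)}^2\leq4\|g_0-\rho_\sigma\|_{(n)}^2+4|(\mu_n-\mu)(\cD\hat w)| .
\end{equation}

\noindent\textbf{Step 1:} the operator $\cD$ involves only tangential derivatives. Let $x=y+\sigma Z$ and $p=p_\cM(x)$. By \eqref{eq:reach},
\[
|p-y-\sigma\pi_yZ|=|\pi_y^\perp(p-y)-(\pi_y-\pi_p)(x-p)|\leq C\sigma^2|Z|^2 .
\]
Together with Lemma~\ref{lem:bias}(i), this gives $\rho_\sigma(x)+Z/\sigma=\pi_yZ/\sigma+\zeta$ with $|\zeta|\leq C(1+|Z|)^2$. Let $\bar w=w*\varphi_\sigma$. Gaussian integration by parts yields
\begin{equation}\label{eq:stein}
\cD w(y)=\tr\big(\nabla\bar w(y)\pi_y\big)+\E[\langle w(x),\zeta\rangle].
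\end{equation}
Let $w\in\mathcal W$. If $\beta\leq1$, then $|\nabla\bar w|\leq2\eta/b$. If $\beta>1$, then $\bar w\circ\Psi_y$ is within $C\eta$ of its Taylor polynomial on $B(0,b)$, and the equivalence of norms on polynomials gives
\[
b^2|\nabla\bar w(y)\pi_y|^2\leq Cb^{-d}\int_{B(y,2b)}|\bar w|^2d\mu+C\eta^2 .
\]
We integrate over $y$, using \eqref{eq:ahlfors} and $\|\bar w\|_{L^2(\mu)}\leq\|w\|$. In both cases,
\begin{equation}\label{eq:inverse}
\|\cD w\|_{L^2(\mu)}\leq C(\|w\|+\eta)/b .
\end{equation}

\noindent\textbf{Step 2:} the linear term. Partition $\cM$ into at most $Cb^{-d}$ cells $E_j\subset B(z_j,b)$. Let $Q_j$ be the Taylor polynomial of $w\in\mathcal W$ at $z_j$, of degree less than $\beta$ on $\R^D$. The remainder $w_j(u)=(w-Q_j)(z_j+bu)$ satisfies $|\nabla^iw_j(u)|\leq C\eta(1+|u|)^\beta$ for $i\leq\ell$. Hence $\|w_j\|_{\mathbb H}\leq C\eta$ in the Hilbert space with norm
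\[
\|\phi\|_{\mathbb H}^2=\sum_{|\alpha|\leq\ell}\int_{\R^D}|\partial^\alpha\phi(u)|^2e^{-|u|}du .
\]
Since $\ell>D/2+1$, the Sobolev embedding on unit balls gives $|\phi(u)|+|\nabla\phi(u)|\leq Ce^{|u|/2}\|\phi\|_{\mathbb H}$. For $y\in E_j$, consider the linear form
\[
\lambda_j(y):\phi\mapsto\cD\big[\phi((\cdot-z_j)/b)\big](y).
\]
By \eqref{eq:stein} and $\sigma\leq b$, it has norm at most $C/b$ on $\mathbb H$. The variable $\Xi_j=\|(\mu_n-\mu)(1_{E_j}\lambda_j)\|_{\mathbb H^*}$ is the norm of a centered empirical mean in a Hilbert space, so $\E[\Xi_j^2]\leq Cb^{d-2}/n$. The remainders contribute at most $C\eta\sum_j\Xi_j$ to $|(\mu_n-\mu)(\cD w)|$.

The function $P=\sum_j1_{E_j}\cD Q_j$ satisfies $|P-\cD w|\leq C\eta/b$, and it belongs to a fixed space of dimension at most $Cb^{-d}$. Expanding in an orthonormal basis of this space, we get $|(\mu_n-\mu)(P)|\leq\Xi_0\|P\|_{L^2(\mu)}$ with $\E[\Xi_0^2]\leq Cb^{-d}/n$. Let $\Xi=C(\Xi_0/b+\sum_j\Xi_j)$. By \eqref{eq:inverse} and Minkowski's inequality,
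\begin{equation}\label{eq:linear}
\forall w\in\mathcal W,\quad|(\mu_n-\mu)(\cD w)|\leq\Xi\,(\|w\|+\eta),\qquad\text{and}\qquad\E[\Xi^2]\leq\frac C{nb^{d+2}} .
\end{equation}

\noindent\textbf{Step 3:} the quadratic term. For a small constant $c_2$, let $\Omega'$ be the event that $\mu_n(B(y,c_2b))\geq cb^d$ for all $y\in\cM$. Chernoff's inequality and a union bound over a net give $\PP(\Omega'^c)\leq Cb^{-d}e^{-cnb^d}\leq Cb^{2k}$ if $C_0$ is large. Thus $\Omega'^c$ contributes at most $C\eta^2$ to $\E[\|\hat w\|^2]$.

On $\Omega'$, let $\|\phi\|_{\cH^\beta}\leq2A$ and $y\in\cM$. Take a bounded number of balls of $\cM$ of radius $c_2b$ inside $\Psi_y(B(0,b))$, such that any choice of one point per ball is $\theta_0b$-dense in the chart. In each ball, choose the sample point where $|\phi|$ is smallest. Applying \eqref{eq:norming} to the Taylor polynomial of $\phi\circ\Psi_y$ gives
\[
|\phi(y)|^2\leq Cb^{-d}\int_{B(y,2b)}|\phi|^2d\mu_n+C\eta^2 .
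\]
We take $\phi=\hat w(\cdot+\sigma z)$ and integrate over $y\sim\mu$ and over the Gaussian variable $z$. This gives $\|\hat w\|^2\leq C(\|\hat w\|_{(n)}^2+\eta^2)$. With \eqref{eq:basic}, \eqref{eq:linear} and Young's inequality, we obtain
\[
\|\hat w\|^2\leq C\big(\|g_0-\rho_\sigma\|_{(n)}^2+\eta^2+\Xi^2\big)\quad\text{on }\Omega'.
\]
The result follows by taking expectations.

\subsection{Proof of Corollary~\ref{cor:sgm}}

We use the variance $u=\sigma^2$ as a decreasing time. After the scaling \eqref{eq:scaling}, the true and estimated reverse processes $Y_u$ and $\hat Y_u$ are driven by a standard Brownian motion, and their drifts are $\rho_{\sqrt u}$ and its estimator. Away from $u=0$, these drifts are linear up to a bounded measurable term, so strong solutions exist \cite{Veretennikov}. The process $(Y_u)$ has the law of $(X+B_u)$ with $X\sim\mu$. Note that $h^{s+1}+n^{-1/2}\leq C\omega_n$. \medbreak

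\noindent\textbf{Step 1:} initialization. The standard Gaussian measure is within total variation distance $C(e^{-T}+\sqrt De^{-2T})\leq Cn^{-2}$ of the law at time $T$ of the forward process started from $\mu_n$. From either initial law, the output has a bounded fourth moment. Indeed, while the drift has the form $(m(x)-x)/u$ with $m$ bounded, this follows by integrating the equation of $\hat Y_u/u$, whose drift is $m/u^2$. In (a), the remaining drift has integral at most $4h\sqrt{\log n}$. In (c), the output lies in $\cN\subset B(0,L)$. Exchanging the two initial laws thus costs at most $Cn^{-1/2}$ in $W_2$. By time reversal, we may then assume that $\hat Y_{h^2}\sim\mu_n^h$ given the sample. \medbreak

\noindent\textbf{Step 2:} the error at noise level $h$. The constants of this step do not depend on $D$. As in \cite{GGNP}, we start from the $\chi^2$ divergence $\chi_n^2$ of $\mu_n^h$ with respect to $\mu^h$. By \eqref{eq:moments}, $\E[\chi_n^2]\leq C/(nh^d)=Ch^{2s}$.

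Let $(\lambda_j,e_j)_{j\geq1}$ be the eigenpairs of the form $\int|\nabla_\cM\psi|^2d\mu$ in $L^2(\mu)$. The Poincar\'e inequality in the charts at scale $r$ gives $\mu(\psi^2)\leq Cr^2\mu(|\nabla_\cM\psi|^2)$ on a subspace of codimension at most $Cr^{-d}$. By the min-max principle, $1+\lambda_j\geq cj^{2/d}$. If $\cM$ is connected, chaining a bounded number of overlapping charts also gives $\lambda_2\geq c$.

Let $S\psi(x)=\Pi_x^\mu(\psi)$, at noise level $h$. This is a contraction from $L^2(\mu)$ to $L^2(\mu^h)$, so $(\mu_n^h-\mu^h)(Se_j)$ is centered with variance at most $1/n$. The component of $\psi$ on the indices $j>h^{-d}$ has $L^2(\mu)$ norm at most $Ch\|\psi\|_{W^{1,2}(\mu)}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:theta}
|(\mu_n^h-\mu^h)(S\psi)|\leq\Theta\,\|\psi\|_{W^{1,2}(\mu)},
\end{equation}
where
\[
\Theta=Ch\chi_n+\Big(\sum_{j\leq h^{-d}}\frac{[(\mu_n^h-\mu^h)(Se_j)]^2}{1+\lambda_j}\Big)^{1/2}.
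\]
We have $\E[\Theta^2]\leq Ch^{2(s+1)}+Cn^{-1}\sum_{j\leq h^{-d}}j^{-2/d}\leq C\omega_n^2$.

Let now $\phi$ be a test function on $\R^D$ with $\mu^h(\phi)=0$, and let $\psi$ be the restriction of $\phi*\varphi_h$ to $\cM$. By Jensen's inequality and the Gaussian Poincar\'e inequality,
\[
\|\phi-S\psi\|_{L^2(\mu^h)}\leq\|\phi(X+hZ)-\psi(X)\|_2\leq h\|\nabla\phi\|_{L^2(\mu^h)} .
\]
Hence
\[
|(\mu_n^h-\mu^h)(\phi)|\leq C\Theta\big(\|\nabla\phi\|_{L^2(\mu^h)}+\|\psi\|_{W^{1,2}(\mu)}\big).
\]
If $\phi$ is $1$-Lipschitz, the bracket is bounded, so $W_1(\mu_n^h,\mu^h)\leq C\Theta$. If $\cM$ is connected, the bracket is at most $C\|\nabla\phi\|_{L^2(\mu^h)}$. The inequality
\[
W_2(\nu,\nu')\leq2\sup\{(\nu'-\nu)(\phi):\|\nabla\phi\|_{L^2(\nu)}\leq1\}
\]
of \cite{Peyre} then gives $W_2(\mu_n^h,\mu^h)\leq C\Theta$. \medbreak

\noindent\textbf{Step 3:} proof of (c). The output has law $\int\Pi_x^{\hat\mu}\,\mu_n^h(dx)$. By \eqref{eq:theta}, the measure $\int\Pi_x^\mu\,\mu_n^h(dx)$ is within $C\Theta$ of $\mu$ in $W_1$. By Proposition~\ref{prop:plugin} and the Cauchy--Schwarz inequality,
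\[
\E\int W_1(\Pi_x^{\hat\mu},\Pi_x^\mu)\,\mu_n^h(dx)\leq Ch^{s+1}(1+\E[\chi_n^2])^{1/2}\leq Ch^{s+1}.
\]

\noindent\textbf{Step 4:} proof of (a). Let $\alpha=2/(d+2)<1$ and
\[
e(\sigma)=h^{s+1}(\sigma/h)^\alpha+n^{-\frac{s+1}{s+d}}.
\]
The projection is $1$-Lipschitz. By \eqref{eq:tweedie} and Jensen's inequality, it changes $\rho_\sigma$ by at most $\E[|Z|^2e^{|Z|^2/4}]/(n\sigma^2)$ in squared $L^2(\mu^\sigma)$ norm. The bandwidth satisfies $b\geq\sigma$ and $1/(nb^{d+2})\leq h^{2s}/\sigma^2$. By Theorem~\ref{thm:erm}(a), the risk of the projected estimator is thus at most $Ce(\sigma)^2/\sigma^4$.

Let $\sigma_j=2^{-j}h$ for $0\leq j\leq j_*$, where $j_*\leq C\log n$ is the first index with $\sigma_{j_*}\leq1/n$. Given the sample, let $P$ and $Q$ be the laws of $Y$ and $\hat Y$. Let $H_j\leq\sqrt2$ be the Hellinger distance between their restrictions to $[\sigma_j^2,h^2]$. The initial laws contribute at most $\chi_n$ to $H_j$, and Girsanov's theorem bounds the contribution of the drifts. Hence
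\[
\E[H_j^2]\leq2\E[\chi_n^2]+C\int_{\sigma_j^2}^{h^2}\frac{e(\sqrt u)^2}{u^2}du\leq C\,\frac{e(\sigma_j)^2}{\sigma_j^2}.
\]
For a $1$-Lipschitz function $\phi$, let $\Delta_j$ be the increment of $\phi$ along the path between the times $\sigma_{j-1}^2$ and $\sigma_j^2$. Its $L^2(P)$ norm is at most $C\sigma_j$. Truncating it at $C\sigma_j\log n$ changes its mean by at most $C\sigma_j/n$ under $P$, and also under $Q$ thanks to the projection. Using $|p-q|\leq2\sqrt p\,|\sqrt p-\sqrt q|+(\sqrt p-\sqrt q)^2$, we get
\[
|P(\Delta_j)-Q(\Delta_j)|\leq C\sigma_j\big(H_j+H_j^2\log n+1/n\big),
\]
uniformly in $\phi$. We have $\sum_j\sigma_j\E[H_j]\leq C\sum_je(\sigma_j)\leq Ch^{s+1}$. Moreover,
\[
\sigma_j\E[H_j^2]\leq Ce(\sigma_j)\min\big(1,e(\sigma_j)/\sigma_j\big)\leq Ch^{s+1}n^{-c}.
\]
Indeed, $e(\sigma_j)/\sigma_j\leq Ch^{1/2}$ if $\sigma_j\geq h^{3/2}$, and $e(\sigma_j)\leq Ch^{s+1}n^{-c}$ otherwise. Below $\sigma_{j_*}^2$, both processes move by at most $C\sqrt{\log n}/n$ on average. Summing over $j$ and adding $W_1(\mu_n^h,\mu^h)$ proves (a). \medbreak

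\noindent\textbf{Step 5:} proof of (b). Let $p=1$, or $p=2$ if $\cM$ is connected. Given the sample, we couple $\hat Y_{h^2}$ and $Y_{h^2}$ optimally for $W_p$ and drive both processes with the same Brownian motion. Let $u_0=\eps^{2k}$. We claim that, for every $q$ and $u\in[u_0,h^2]$,
\begin{equation}\label{eq:stay}
\|\delta_\cN(Y_u)\|_q+\|\delta_\cN(\hat Y_u)\|_q\leq C\sqrt u .
\end{equation}
For $Y_u$, this follows from Lemma~\ref{lem:interp}(i) applied at $Y_0$. For $\hat Y_u$, let $V=\delta_\cN^2$. The function $V-|\cdot|^2$ is concave, so $\Delta V\leq2D$ in the sense of distributions, and $\nabla V=2(\id-p_\cN)$ almost everywhere. Since $\hat Y_u$ has a density, we may apply It\^o's formula to mollifications of $V$ and pass to the limit. For $q\geq2$, the function $M(u)=\E[V(\hat Y_u)^q]$ then satisfies, in integrated form,
\[
-M'(u)\leq q\,\E\Big[V^{q-1}\Big(-\frac{2V}u+2R\sqrt V+D+2(q-1)\Big)\Big]\leq-\frac{3q}{2u}M+CM^{1-1/q}.
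\]
Thus $z=M/u^q$ satisfies $-uz'\leq-\frac q2z+Cz^{1-1/q}$. Since the sample lies on $\cN$, we have $z(h^2)\leq\E[|Z|^{2q}]$. Hence $z$ stays bounded as $u$ decreases, which proves \eqref{eq:stay}.

Next, let $\xi_\cN=\id-p_\cN$, and let $x,x'\in\R^D$ with $\delta_\cN(x')\leq\tau/4$. The vector $w=p_\cN(x)-p_\cN(x')$ satisfies $|w|\leq C|x-x'|$, because either $\delta_\cN(x)\leq\tau/2$ or $|x-x'|\geq\tau/4$. By \eqref{eq:reach},
\begin{align*}
-\langle\xi_\cN(x)-\xi_\cN(x'),x-x'\rangle&\leq-\langle\xi_\cN(x)-\xi_\cN(x'),w\rangle\\
&\leq C\big(\delta_\cN(x)+\delta_\cN(x')\big)|x-x'|^2 .
\end{align*}
In addition, the fields of $\cV(s-1,h,R)$ are $R/h$-Lipschitz. Consider the event
\[
G=\Big\{\sup_{u\leq h^2}\delta_\cN(Y_u)\leq\frac\tau4,\ \ \int_{u_0}^{h^2}\frac{\delta_\cN(Y_u)+\delta_\cN(\hat Y_u)}u\,du\leq1\Big\}.
\]
Both variables in this definition have $L^q$ norm at most $Ch$, so $\PP(G^c)\leq Ch^q$ for every $q$. As the outputs have bounded fourth moments, the contribution of $G^c$ is negligible. On $G$, Gr\"onwall's lemma gives
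\[
|\hat Y_{u_0}-Y_{u_0}|\leq C|\hat Y_{h^2}-Y_{h^2}|+C\int_{u_0}^{h^2}|\hat\rho_{\sqrt u}-\rho_{\sqrt u}|(Y_u)\,du .
\]
The first term has $L^p$ norm at most $C\omega_n$ by Step 2. Given the sample, $Y_u\sim\mu^{\sqrt u}$. By Theorem~\ref{thm:erm}(b), the second term therefore has $L^2$ norm at most
\[
C\int_{u_0}^{h^2}\Big(h^{s-1}+u^{\frac{s-1}2}+\frac{\eps^k}u\Big)du\leq C\big(h^{s+1}+\eps^k\log n\big)\leq Ch^{s+1}.
\]
Finally, on $[0,u_0]$ both processes move by $O(\eps^k)$ in $L^2$. This concludes the proof.

\begin{thebibliography}{99}

\bibitem{AL} E.~Aamari and C.~Levrard. Nonasymptotic rates for manifold, tangent space and curvature estimation. \emph{Ann. Statist.}, 47, 2019.

\bibitem{ADR} I.~Azangulov, G.~Deligiannidis and J.~Rousseau. Convergence of diffusion models under the manifold hypothesis in high-dimensions. arXiv:2409.18804.

\bibitem{BPT} T.~Bonis, T.~M. Pham Ngoc and V.~C. Tran. Optimal score function estimation via derivative constraints. arXiv:2606.19084.

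\bibitem{CBB} S.~Chakraborty, Q.~Berthet and P.~L. Bartlett. Generalization properties of score-matching diffusion models for intrinsically low-dimensional data. arXiv:2603.03700.

\bibitem{Divol} V.~Divol. Measure estimation on manifolds: an optimal transport approach. \emph{Probab. Theory Related Fields}, 183, 2022.

\bibitem{DKXZ} Z.~Dou, S.~Kotekal, Z.~Xu and H.~H. Zhou. From optimal score matching to optimal sampling. arXiv:2409.07032.

\bibitem{Federer} H.~Federer. Curvature measures. \emph{Trans. Amer. Math. Soc.}, 93, 1959.

\bibitem{Fu} G.~Fu, T.~Suzuki, W.~S. Lee and A.~Nitanda. Intrinsic Wasserstein rates for score-based generative models on smooth manifolds. arXiv:2605.15822.

\bibitem{GGNP} Z.~Goldfeld, K.~Greenewald, J.~Niles-Weed and Y.~Polyanskiy. Convergence of smoothed empirical measures with applications to entropy estimation. \emph{IEEE Trans. Inform. Theory}, 66, 2020.

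\bibitem{HP} U.~G. Haussmann and E.~Pardoux. Time reversal of diffusions. \emph{Ann. Probab.}, 14, 1986.

\bibitem{KS} D.~Krieg and M.~Sonnleitner. Random points are optimal for the approximation of Sobolev functions. \emph{IMA J. Numer. Anal.}, 44, 2024.

\bibitem{KWL} S.~Kumar, Y.~Wang and L.~Lin. Flow matching is adaptive to manifold structures. arXiv preprint, 2026.

\bibitem{NWB} J.~Niles-Weed and Q.~Berthet. Minimax estimation of smooth densities in Wasserstein distance. \emph{Ann. Statist.}, 50, 2022.

\bibitem{Oko} K.~Oko, S.~Akiyama and T.~Suzuki. Diffusion models are minimax optimal distribution estimators. In \emph{ICML}, 2023.

\bibitem{Peyre} R.~Peyre. Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance. \emph{ESAIM Control Optim. Calc. Var.}, 24, 2018.

\bibitem{SHH} Z.~Shen, Y.-P. Hsieh and N.~He. Manifold generalization provably proceeds memorization in diffusion models. arXiv:2603.23792.

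\bibitem{Stein} E.~M. Stein. \emph{Singular Integrals and Differentiability Properties of Functions}. Princeton University Press, 1970.

\bibitem{SAL} A.~St\'ephanovitch, E.~Aamari and C.~Levrard. Generalization bounds for score-based generative models: a synthetic proof. arXiv preprint, 2025.

\bibitem{TY23} R.~Tang and Y.~Yang. Minimax rate of distribution estimation on unknown submanifolds under adversarial losses. \emph{Ann. Statist.}, 51, 2023.

\bibitem{TY24} R.~Tang and Y.~Yang. Adaptivity of diffusion models to manifold structures. In \emph{AISTATS}, 2024.

\bibitem{Tsybakov} A.~B. Tsybakov. \emph{Introduction to Nonparametric Estimation}. Springer, 2009.

\bibitem{Veretennikov} A.~Yu. Veretennikov. On strong solutions and explicit formulas for solutions of stochastic integral equations. \emph{Math. USSR Sb.}, 39, 1981.

\bibitem{Vincent} P.~Vincent. A connection between score matching and denoising autoencoders. \emph{Neural Comput.}, 23, 2011.

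\bibitem{Zhang} Z.~Zhang, K.~Huang, T.~Zhao, M.~Wang and M.~Chen. Diffusion model for manifold data: score decomposition, curvature, and statistical complexity. arXiv:2603.20645.

\end{thebibliography}

\end{document}
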